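\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\title{\textbf{Simplicity of real analytic diffeomorphism groups\\ of Euclidean spaces and cylinders}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\operatorname{Diff}^{\infty}}
\newcommand{\A}{\operatorname{Diff}^{\omega}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\maketitle

\paragraph{Abstract.} We prove that the group of orientation preserving real analytic diffeomorphisms of $\R^n$ is simple for every $n\geq 1$. In fact, if $f$ is any element other than the identity, then every element is a product of at most $216$ conjugates of $f^{\pm1}$. More generally, let $N$ be a closed connected manifold or the interior of a compact connected manifold with boundary. Then the analytic diffeomorphisms of $N\times\R$ that are isotopic to the identity form a simple group, with a similar bound depending only on the dimension. For an arbitrary connected $N$, we identify the nontrivial normal subgroups of the analytic diffeomorphism group of $N\times\R$ with the open normal subgroups of its smooth diffeomorphism group.

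\section{Introduction and main results}
\label{section:1}

By theorems of Epstein \cite{Ep} and Thurston \cite{Th}, the identity component of the group of compactly supported $\mathcal C^\infty$ diffeomorphisms of a connected manifold is simple. The real analytic version of the question goes back to Herman, who proved simplicity for tori \cite{He1}. Tsuboi \cite{Ts2} later proved perfectness for closed manifolds with suitable circle actions. Herman also studied the analytic diffeomorphisms of $\R^n$ in \cite{He2}; as we recall that note, it shows that the orientation preserving ones form a perfect group. We know of no earlier proof of simplicity for a noncompact manifold. This is the problem treated here.

Manifolds are Hausdorff and second countable, and have no boundary unless one is mentioned. \emph{Smooth} means $\mathcal C^\infty$, and \emph{analytic} means real analytic. An \emph{isotopy} of $M$ is a smooth family $(g_s)_{s\in[0,1]}$ of diffeomorphisms of $M$ with $g_0=\id$; no condition is imposed on supports. We write $\D(M)$ for the group of smooth diffeomorphisms of $M$, and $\D_0(M)$ for the subgroup of endpoints $g_1$ of isotopies. If $M$ is analytic, then $\A(M)$ is the group of its analytic diffeomorphisms, and
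$$\A_0(M):=\A(M)\cap\D_0(M).$$
For $M=\R^n$, the subscript $0$ just means that orientation is preserved. Indeed, if $g(0)=0$, then the maps $x\mapsto g(sx)/s$ join $g$ to its derivative at the origin.

Two features set the noncompact analytic problem apart.
\begin{itemize}
\item The smooth analogue is false. If $M$ is noncompact, the compactly supported elements form a proper normal subgroup of $\D_0(M)$, and further normal subgroups arise from the individual ends \cite{Mc,Sc}.
\item An analytic diffeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity. Thus those normal subgroups contain no nontrivial analytic element. For the same reason, an analytic diffeomorphism cannot be factored into analytic ones with small supports, which is the first step of the usual proofs of simplicity.
\end{itemize}

\begin{definition}
\label{def:1.1}
Let $M$ be a connected manifold, $G$ a nontrivial group and $k$ a positive integer.
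\begin{enumerate}
\item[(1)] (Cylinder). We call $M$ a \emph{cylinder} if it is diffeomorphic to $N\times\R$ for some manifold $N$, which may be a point.
\item[(2)] (Tame manifold). We call $M$ \emph{tame} if it is diffeomorphic to the interior of a compact manifold with nonempty boundary.
\item[(3)] ($k$-simple group). We call $G$ \emph{$k$-simple} if, for every $f\in G\setminus\{1\}$, each element of $G$ is a product of at most $k$ conjugates of $f$ and $f^{-1}$. Such a group is simple.
\end{enumerate}
\end{definition}

Our main results are the next two theorems.

\begin{theorem}[Euclidean spaces]
\label{thm:1.2}
For every $n\geq1$, the group of orientation preserving analytic diffeomorphisms of $\R^n$ is $216$-simple.
\end{theorem}

\begin{theorem}[Tame cylinders]
\label{thm:1.3}
Let $M$ be a connected analytic manifold of dimension $n$ that is a tame cylinder. Then $\A_0(M)$ is $96n$-simple. Moreover, each of its elements is a product of three commutators.
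\end{theorem}

We have not tried to optimize the constants.

\begin{example}[Tame cylinders]
\label{ex:1.4}
Theorem \ref{thm:1.3} applies to $N\times\R^d$ for every closed connected manifold $N$ and every $d\geq1$. No symmetry of $N$ is required. In particular, it applies to $\R^n\setminus\{0\}$ for $n\geq 2$ and to every noncompact connected Lie group. It also applies to $N\times\R$ for every tame $N$.
\end{example}

The translation $(y,t)\mapsto(y,t+1)$ of $N\times\R$ is the time-one map of a complete analytic vector field. So are its inverse and its analytic conjugates. Hence Theorem \ref{thm:1.3} has the following consequence.

\begin{corollary}
\label{cor:1.5}
If $M$ is as in Theorem \ref{thm:1.3}, then every element of $\A_0(M)$ is a product of at most $96n$ time-one maps of complete analytic vector fields. In particular, it is the endpoint of an analytic isotopy.
\end{corollary}

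For cylinders that are not assumed tame, the normal subgroups can still be described in purely smooth terms. All groups of diffeomorphisms will carry the strong (Whitney) $\mathcal C^\infty$ topology.

\begin{theorem}[Arbitrary cylinders]
\label{thm:1.6}
Let $M$ be a connected analytic manifold that is a cylinder. Then $L\mapsto L\cap\A(M)$ is a bijection from the set of open normal subgroups of $\D(M)$ onto the set of all nontrivial normal subgroups of $\A(M)$. For each such $L$, the inclusion induces an isomorphism
$$\A(M)/(L\cap\A(M))\cong\D(M)/L.$$
\end{theorem}

\begin{corollary}
\label{cor:1.7}
If $M$ is as in Theorem \ref{thm:1.3}, then the nontrivial normal subgroups of $\A(M)$ are exactly the preimages of the normal subgroups of the mapping class group $\D(M)/\D_0(M)$. In particular, $\A(\R^n)$ has exactly three normal subgroups.
\end{corollary}

The product structure is used in an essential way. Our argument does not cover closed manifolds, or open manifolds that are not cylinders, such as the plane with two points removed.

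The proofs have two parts. In Sections \ref{section:2} and \ref{section:3} we write smooth diffeomorphisms as products of boundedly many smooth conjugates of a given diffeomorphism. The tools there are classical: the double commutator argument of Anderson and Epstein \cite{An,Ep}, and factorizations along the ends of a manifold of the kind used in \cite{LM,Mc,Sc}. Replacing the conjugating maps by analytic approximations leaves a small error. In Section \ref{section:4} we show that the analytic conjugacy class of the translation has nonempty interior. The idea of obtaining analytic conjugacies from the uniqueness of the analytic structure on a quotient is familiar from Haefliger's work on analytic foliations of codimension one \cite{Ha}. In Section \ref{section:5} we use this conjugacy class to remove the error and prove the results stated above.

\section{Products of conjugates in smooth manifolds}
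\label{section:2}

We begin with the known results that will be used.
\begin{enumerate}
\item[(F1)] For manifolds $M$ and $M'$, the diffeomorphisms form an open subset of $\mathcal C^\infty(M,M')$ in the strong topology, and $\D(M)$ is a topological group \cite[Chapter 2]{Hi}, \cite{Mi}.
\item[(F2)] Fix a complete Riemannian metric on $M$. For a vector field $\xi$, let $\exp\xi$ denote the map $x\mapsto\exp_x\xi(x)$. Then $\xi\mapsto\exp\xi$ is a homeomorphism from a neighborhood of $0$ in the space of vector fields onto a neighborhood of $\id$ in $\D(M)$ \cite{Mi}. The zero field has a basis of convex neighborhoods, so $\D_0(M)$ is open in $\D(M)$.
\item[(F3)] Every smooth manifold has a compatible analytic structure. If $M$ and $M'$ are analytic, then the analytic maps are dense in $\mathcal C^\infty(M,M')$ in the strong topology (Whitney, Morrey and Grauert; see \cite{Gr,Mo} and \cite[Section 2.5]{Hi}).
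\item[(F4)] In the group of endpoints of compactly supported isotopies of $\R^n$, every element is a product of two commutators. This refinement of Thurston's theorem is proved in \cite{BIP,Ts1}.
\end{enumerate}
By (F1) and (F3), every smooth diffeomorphism between analytic manifolds can be approximated by analytic diffeomorphisms. In view of (F2), the group $\A_0(M)$ is dense in $\D_0(M)$.

\begin{notation}
\label{not:2.1}
We put $[a,b]:=aba^{-1}b^{-1}$. For $a,b\in\D(M)$, we write $a\sim b$ if $a=ubu^{-1}$ for some $u\in\D_0(M)$. For $f\in\D(M)$, let $C_k(f)$ be the set of products of at most $k$ elements of the form $uf^{\pm1}u^{-1}$ with $u\in\D_0(M)$. This set is invariant under inversion and under conjugation by $\D_0(M)$.
\end{notation}

\begin{definition}
\label{def:2.2}
Let $M$ be a smooth manifold of dimension $n$.
\begin{enumerate}
\item[(1)] (Ball system). A \emph{ball system} in $M$ is a locally finite family $\{B_j\}$ of pairwise disjoint, relatively compact open sets, each diffeomorphic to $\R^n$.
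\item[(2)] (Scattered diffeomorphism). A diffeomorphism is \emph{scattered along} $\{B_j\}$ if it is the identity outside $\bigcup B_j$ and restricts on each $B_j$ to the endpoint of a compactly supported isotopy of $B_j$. It is \emph{scattered} if it is scattered along some ball system.
\end{enumerate}
\end{definition}

By local finiteness, arbitrary compactly supported isotopies of the sets $B_j$ fit together to give an isotopy of $M$. In particular, scattered diffeomorphisms belong to $\D_0(M)$.

\begin{lemma}
\label{lem:2.3}
Let $f\in\D(M)$ have a nowhere dense set of fixed points, where $\dim M\geq1$. Then every scattered diffeomorphism of $M$ belongs to $C_8(f)$.
\end{lemma}
\begin{proof}
Fix a ball system $B_1,B_2,\ldots$, finite or infinite. By (F4), applied in each $B_j$, it suffices to show that $[\alpha,\beta]\in C_4(f)$ whenever $\alpha$ and $\beta$ are scattered along this system.

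Choose inductively points $x_j\in B_j$ such that $f(x_j)\neq x_j$ and $x_j\neq f^{\pm1}(x_i)$ for $i<j$. The sets $X=\{x_1,x_2,\ldots\}$ and $f(X)$ are closed and disjoint, so they have disjoint open neighborhoods $O_1$ and $O_2$. The open set $O:=O_1\cap f^{-1}(O_2)$ meets every $B_j$ and satisfies $O\cap f(O)=\varnothing$.

A compact subset of $\R^n$ can be moved into any nonempty open set by a compactly supported isotopy. After conjugating $\alpha$ and $\beta$ by one scattered diffeomorphism, we may therefore assume that both are supported in $O$. Then $\gamma:=f\alpha^{-1}f^{-1}$ is supported in $f(O)$, so it commutes with $\alpha$ and $\beta$. Since $\alpha\gamma=[\alpha,f]\in C_2(f)$, we get
$$[\alpha,\beta]=[\alpha\gamma,\beta]\in C_4(f),$$
as required.
\end{proof}

\begin{lemma}
\label{lem:2.4}
Every smooth manifold $P$ of dimension $d\geq0$ is covered by $d+1$ ball systems.
\end{lemma}
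\begin{proof}
Choose a smooth triangulation of $P$. Suppose that $k$ ball systems cover the $(k-1)$-skeleton, where $0\leq k\leq d$. The uncovered part of each $k$-simplex is a compact subset of its interior, so it lies in a smooth closed $k$-disc contained in that interior. These discs are pairwise disjoint and form a locally finite family. Thin tubular neighborhoods of slightly larger open discs form a ball system. Together with the previous systems, it covers the $k$-skeleton.
\end{proof}

\begin{lemma}
\label{lem:2.5}
Let $P$ be a manifold covered by $q$ ball systems, and let $\lambda$ be an increasing smooth diffeomorphism of $\R$. Then $\id_P\times\lambda$ is a product of $2q$ scattered diffeomorphisms of $P\times\R$. If $\lambda$ is the identity near $-\infty$, then all the ball systems involved can be chosen inside $P\times[a,\infty)$ for some $a\in\R$.
\end{lemma}
\begin{proof}
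Choose numbers $a_k,b_k$, $k\in\mathbb Z$, such that $b_k\to\pm\infty$ as $k\to\pm\infty$ and both $a_k$ and $\lambda(a_k)$ lie in $(b_k,b_{k+1})$. There is an increasing diffeomorphism $\lambda_1$ that equals the identity near each $b_k$ and equals $\lambda$ near each $a_k$. Then $\lambda_2:=\lambda_1^{-1}\lambda$ is the identity near each $a_k$. If $\lambda$ is the identity near $-\infty$, we can arrange the same for $\lambda_1$ and $\lambda_2$.

It is thus enough to write $\id_P\times\mu$ as a product of $q$ scattered diffeomorphisms, where $\mu$ is increasing and is the identity near a closed discrete set that is unbounded in both directions. Let $\{I_k\}$ be the complementary intervals of that set.

Denote the given ball systems in $P$ by $\{V_{ij}\}_j$, $1\leq i\leq q$. Choose a smooth partition of unity $\chi_1,\ldots,\chi_q$ with $\supp\chi_i\subset\bigcup_jV_{ij}$. Each set $V_{ij}\cap\supp\chi_i$ is compact. For a smooth function $\theta:P\to[0,1]$, the formula
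$$\Lambda_\theta(y,t):=\bigl(y,(1-\theta(y))t+\theta(y)\mu(t)\bigr)$$
defines a diffeomorphism that preserves every set $\{y\}\times I_k$. Put $\theta_0:=0$ and $\theta_i:=\chi_1+\cdots+\chi_i$. The isotopy
$$s\mapsto\Lambda_{\theta_{i-1}}^{-1}\Lambda_{\theta_{i-1}+s\chi_i}$$
is supported in $\supp\chi_i\times\supp\mu$. Its endpoint is therefore scattered along $\{V_{ij}\times I_k\}_{j,k}$. The product of these $q$ endpoints is $\Lambda_{\theta_q}=\id_P\times\mu$. For the last assertion, discard the intervals $I_k$ on which $\mu$ is the identity.
\end{proof}

\section{Factorization in tame manifolds}
\label{section:3}

The following conjugacy criterion is needed both here and in Section \ref{section:4}.

\begin{lemma}
\label{lem:3.1}
Let $r:M\to\R$ be a continuous function, $R\in\D(M)$, $(g_s)$ an isotopy of $M$, and $\delta>0$. Assume that
\begin{enumerate}
\item[(i)] $r\circ R\geq r$,
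\item[(ii)] each $g_s$ is the identity on $\{r<0\}$,
\item[(iii)] $r((g_sR)^{-1}(x))\leq r(x)-\delta$ whenever $r(x)\geq0$ and $s\in[0,1]$.
\end{enumerate}
Then $g_1R\sim R$. Equivalently, $g_1=[u,R]$ for some $u\in\D_0(M)$.
\end{lemma}
\begin{proof}
By (i) and (ii), the map $(g_sR)^{-1}$ sends $\{r<0\}$ into itself. Hence (iii) shows that, for every positive integer $k$,
\begin{equation}
\label{eq:escape}
(g_sR)^{-j}(\{r<k\delta\})\subset\{r<0\}\quad\text{for all }j\geq k\text{ and }s\in[0,1].
\end{equation}
For $s=0$, this is a statement about $R^{-j}$. Put $u_{s,j}:=(g_sR)^jR^{-j}$. Then
$$u_{s,j+1}=(g_sR)^jg_sR^{-j},\qquad u_{s,j+1}^{-1}=R^jg_s^{-1}(g_sR)^{-j}.$$
By (ii) and \eqref{eq:escape}, the restrictions of $u_{s,j}$ and $u_{s,j}^{-1}$ to the open set $\{r<k\delta\}$ do not depend on $j\geq k$. Consequently the limits $u_s:=\lim_ju_{s,j}$ and $\lim_ju_{s,j}^{-1}$ exist, are smooth on $M\times[0,1]$, and are inverse to each other for each $s$. Since $u_0=\id$, the family $(u_s)$ is an isotopy. Passing to the limit in $u_{1,j+1}R=g_1Ru_{1,j}$ gives $g_1R=u_1Ru_1^{-1}$.
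\end{proof}

\begin{proposition}
\label{prop:3.2}
Let $M$ be the interior of a compact manifold whose boundary $P$ is nonempty and is covered by $q$ ball systems. Every $g\in\D_0(M)$ can be written as
$$g=c\,[u,R],$$
where $c$ is the endpoint of a compactly supported isotopy, $u\in\D_0(M)$, and $R$ is a product of $2q$ scattered diffeomorphisms.
\end{proposition}
\begin{proof}
A collar gives an open subset $P\times\R$ of $M$ such that, for every $a\in\R$, the set $P\times[a,\infty)$ is closed in $M$ and has relatively compact complement. Define $r(y,\tau):=\max\{\tau,-2\}$ on $P\times\R$, and $r:=-2$ elsewhere. The function $r$ is continuous and its sublevel sets are compact.

Let $(g_s)$ be an isotopy with $g_1=g$. By the isotopy extension theorem \cite[Section 8.1]{Hi}, there is a compactly supported isotopy $(c_s)$ that agrees with $(g_s)$ on $\{r\leq0\}$. The isotopy $b_s:=c_s^{-1}g_s$ is the identity on $\{r\leq0\}$. For $\tau\geq0$, set
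$$m(\tau):=\max\{r(b_s^{-1}(x)):\ r(x)\leq\tau,\ s\in[0,1]\}.$$
This function is finite and nondecreasing. We can therefore choose an increasing diffeomorphism $\lambda$ of $\R$, equal to the identity on $(-\infty,-1]$, such that $\lambda(\tau)\geq\tau$ for all $\tau$ and
$$\lambda(\tau-\tfrac12)\geq m(\tau)\quad\text{for }\tau\geq0.$$
Let $R$ be $\id_P\times\lambda$, extended by the identity to $M$. By Lemma \ref{lem:2.5}, it is a product of $2q$ scattered diffeomorphisms of $M$. The ball systems are locally finite in $M$ because they lie in a closed set $P\times[a,\infty)$.

Clearly $r\circ R\geq r$. If $r(x)\geq0$, then $r(b_s^{-1}(x))\geq0$ and
$$r((b_sR)^{-1}(x))=\lambda^{-1}\bigl(r(b_s^{-1}(x))\bigr)\leq\lambda^{-1}\bigl(m(r(x))\bigr)\leq r(x)-\tfrac12.$$
Lemma \ref{lem:3.1} gives $b_1=[u,R]$ with $u\in\D_0(M)$, so $g=c_1[u,R]$.
\end{proof}

On a cylinder $M=N\times\R$, we denote by $t$ the projection to $\R$ and by $T$ the translation $(y,t)\mapsto(y,t+1)$. Note that $T\in\D_0(M)$.

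\begin{proposition}
\label{prop:3.3}
Let $M=N\times\R$ be tame of dimension $n$. Every $g\in\D_0(M)$ can be written as
$$g=[v,T^m]\,[u,R],$$
where $u,v\in\D_0(M)$, $m$ is a positive integer, and $R$ is a product of $2n$ scattered diffeomorphisms.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:2.4} and Proposition \ref{prop:3.2}, we have $g=c_1[u,R]$, where $R$ is as stated and $(c_s)$ is a compactly supported isotopy. Choose $a$ such that this isotopy is supported in $\{t\geq a\}$. Choose a positive integer $m$ such that $t\circ c_s^{-1}\leq t+m-1$ for all $s$. Lemma \ref{lem:3.1} applies to the function $t-a$, the map $T^m$ and the isotopy $(c_s)$, with $\delta=1$. It gives $c_1=[v,T^m]$.
\end{proof}

\section{The conjugacy class of the translation}
\label{section:4}

In this section $M=N\times\R$, where $N$ is an arbitrary connected analytic manifold.

\begin{lemma}
\label{lem:4.1}
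The identity has an open neighborhood $\mathcal N\subset\D_0(M)$ such that $eT\sim T$ for every $e\in\mathcal N$.
\end{lemma}
\begin{proof}
Choose a smooth function $\chi:M\to[0,1]$ equal to $0$ on $\{t\leq-1\}$ and to $1$ on $\{t\geq0\}$. Let $\mathcal O$ be a convex neighborhood of the zero vector field such that, for every $\xi\in\mathcal O$, the map $\exp\xi$ is a diffeomorphism and $|t\circ\exp\xi-t|<1/6$. Multiplication by $\chi$ is continuous in the strong topology. By (F2), there is an open neighborhood $\mathcal N$ of the identity each element of which has the form $e=\exp\xi$ with $\xi\in\mathcal O$ and $\chi\xi\in\mathcal O$.

For such an $e$, consider the isotopies
$$p_s:=\exp(s\chi\xi),\qquad q_s:=p_s^{-1}\circ\exp(s\xi).$$
Then $e=p_1q_1$. The map $p_s$ is the identity on $\{t\leq-1\}$ and changes $t$ by less than $1/6$. The map $q_s$ is the identity on $\{t\geq0\}$ and changes $t$ by less than $1/3$.

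We use Lemma \ref{lem:3.1} twice. First take the function $-t$, the map $T^{-1}$ and the isotopy $(q_s^{-1})$. Condition (iii) holds with $\delta=2/3$, since $(q_s^{-1}T^{-1})^{-1}=Tq_s$ increases $t$ by at least $2/3$. Thus $q_1^{-1}T^{-1}\sim T^{-1}$. Inverting and then conjugating by $T^{-1}$, we obtain $q_1T\sim T$.

Next take the function $t+1$, the map $q_1T$ and the isotopy $(p_s)$. Each $p_sq_1T$ increases $t$ by at least $1/2$, so the hypotheses hold with $\delta=1/2$. Hence $eT=p_1q_1T\sim q_1T\sim T$.
\end{proof}

\begin{lemma}
\label{lem:4.2}
If $h\in\A(M)$ and $h\sim T$, then $h=vTv^{-1}$ for some $v\in\A_0(M)$.
\end{lemma}
\begin{proof}
Write $h=uTu^{-1}$ with $u\in\D_0(M)$. The cyclic groups generated by $T$ and by $h$ act freely, properly and analytically. So the quotients $M_T$ and $M_h$ are analytic manifolds, and the two quotient maps are analytic coverings. The map $u$ induces a smooth diffeomorphism $\bar u:M_T\to M_h$.

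By (F1)--(F3), there is an analytic diffeomorphism $\bar v:M_T\to M_h$ so close to $\bar u$ that $\bar u^{-1}\bar v$ is the endpoint of an isotopy of $M_T$. Lift this isotopy to an isotopy $(w_s)$ of $M$. By uniqueness of lifts, $w_sT=Tw_s$ for all $s$.

Put $v:=uw_1\in\D_0(M)$. This diffeomorphism covers $\bar v$, so it is analytic. Moreover, $vTv^{-1}=uTu^{-1}=h$.
\end{proof}

Together, the two lemmas give the following statement.

\begin{proposition}
\label{prop:4.3}
Let $\mathcal N$ be as in Lemma \ref{lem:4.1}. Every analytic element of the open set $\mathcal NT$ is conjugate to $T$ in $\A_0(M)$. In particular, every $e\in\mathcal N\cap\A(M)$ has the form $e=[w,T]$ with $w\in\A_0(M)$.
\end{proposition}

\section{Normal subgroups of analytic diffeomorphism groups}
\label{section:5}

Let $M$ be a connected analytic manifold of dimension $n$ that is a cylinder. By (F1) and (F3), we may assume that $M=N\times\R$ as an analytic manifold. We keep the neighborhood $\mathcal N$ of Lemma \ref{lem:4.1}.

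For $f\in\A(M)$, define $C^\omega_k(f)$ in the same way as $C_k(f)$, but with the conjugating maps taken from $\A_0(M)$. The next lemma turns smooth factorizations into analytic ones.

\begin{lemma}
\label{lem:5.1}
Let $f\in\A(M)$, and suppose that $T\in C_l(f)$. Then
$$\mathcal N\cap\A(M)\subset C^\omega_{2l}(f)\qquad\text{and}\qquad C_k(f)\cap\A(M)\subset C^\omega_{k+2l}(f)\quad\text{for all }k.$$
\end{lemma}
\begin{proof}
The group operations are continuous and $\A_0(M)$ is dense in $\D_0(M)$. Hence $C^\omega_k(f)$ is dense in $C_k(f)$ for every $k$.

In particular, the neighborhood $\mathcal NT$ of $T$ contains an element of $C^\omega_l(f)$. By Proposition \ref{prop:4.3}, this element is conjugate to $T$ in $\A_0(M)$, so $T\in C^\omega_l(f)$. By the same proposition, each $e\in\mathcal N\cap\A(M)$ equals $(wTw^{-1})T^{-1}$ with $w\in\A_0(M)$. This proves the first inclusion.

Now let $g\in C_k(f)$ be analytic. Choose $g'\in C^\omega_k(f)$ so close to $g$ that $e:=(g')^{-1}g$ lies in $\mathcal N$. Since $e$ is analytic, the first inclusion gives $g=g'e\in C^\omega_{k+2l}(f)$.
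\end{proof}

Let $f\in\A(M)\setminus\{\id\}$. As $M$ is connected, the identity theorem shows that the fixed point set of $f$ is nowhere dense. Thus Lemma \ref{lem:2.3} applies to $f$. Combining it with Lemmas \ref{lem:2.4} and \ref{lem:2.5} for $P=N$, we get
\begin{equation}
\label{eq:T}
T^m\in C_{16n}(f)\quad\text{for every integer }m.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
Let $f\in\A_0(\R^n)\setminus\{\id\}$ and $g\in\D_0(\R^n)$. The sphere $\mathbb S^{n-1}$ is covered by two ball systems, namely the complements of the two poles. Write $g=c\,[u,R]$ as in Proposition \ref{prop:3.2}, with $q=2$. The map $c$ is scattered along a single large ball, and $R$ is a product of four scattered diffeomorphisms. By Lemma \ref{lem:2.3}, we have $c\in C_8(f)$ and $R\in C_{32}(f)$, so $g\in C_{72}(f)$.

This holds in particular for $g=T$. Lemma \ref{lem:5.1}, with $k=l=72$, now gives $\A_0(\R^n)\subset C^\omega_{216}(f)$.
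\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.3}]
Let $f\in\A(M)\setminus\{\id\}$ and $g\in\A_0(M)$. Write $g=[v,T^m][u,R]$ as in Proposition \ref{prop:3.3}. Both $T^m$ and $R$ lie in $C_{16n}(f)$, by \eqref{eq:T} and Lemma \ref{lem:2.3}. Hence $g\in C_{64n}(f)$. Lemma \ref{lem:5.1}, with $k=64n$ and $l=16n$, yields
\begin{equation}
\label{eq:all}
\A_0(M)\subset C^\omega_{96n}(f)\quad\text{for every }f\in\A(M)\setminus\{\id\}.
\end{equation}
In particular, $\A_0(M)$ is $96n$-simple.

For the second assertion, approximate $u,v,R$ by elements $u',v',R'$ of $\A_0(M)$. If the approximations are close enough, then $g=[v',T^m][u',R']e$ with $e\in\mathcal N\cap\A(M)$. By Proposition \ref{prop:4.3}, the element $e$ is a commutator in $\A_0(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.6}]
Let $L$ be an open normal subgroup of $\D(M)$. It is closed and nontrivial, and each of its cosets is open. Since $\A(M)$ is dense in $\D(M)$, the group $L$ is the closure of $L\cap\A(M)$, and the homomorphism $\A(M)\to\D(M)/L$ is surjective. This gives the stated isomorphism. It also shows that $L\cap\A(M)$ is nontrivial and determines $L$.

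Conversely, let $H$ be a nontrivial normal subgroup of $\A(M)$, and choose $f\in H\setminus\{\id\}$. By \eqref{eq:T} and Lemma \ref{lem:5.1}, the subgroup $H$ contains $\mathcal N\cap\A(M)$. It is therefore open, and hence closed, in $\A(M)$. Let $L$ be its closure in $\D(M)$, so that $L\cap\A(M)=H$. The subgroup $L$ contains $\mathcal N$, so it is open. It is normal because it is closed and is normalized by the dense subgroup $\A(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.7}]
By \eqref{eq:all}, every nontrivial normal subgroup of $\A(M)$ contains $\A_0(M)$. Theorem \ref{thm:1.6}, with $L=\D_0(M)$, identifies $\A(M)/\A_0(M)$ with the mapping class group. For $M=\R^n$, that group has order two.
\end{proof}

\end{document}
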